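\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ab}{\bar a}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\bllt}{$\blacktriangleright$\;\;}
\newcommand{\para}[1]{\medskip\noindent{\bfseries #1:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{A KMT theorem for random surfaces, and the law of their maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{The KMT theorem and random surfaces}
Our starting point is the strong embedding theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}.

\bllt {\bf KMT for random walks}: A walk whose i.i.d.\ steps have mean zero, variance one and an exponential moment can be coupled with a Brownian motion so that, outside an event of probability $e^{-u}$, the two stay within $C(\log n+u)$ of each other up to time $n$.

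If the steps have density proportional to $e^{-V}$, a path of the walk has weight $\exp\{-\sum V(\text{increments})\}$. With a two-dimensional index set, the same weight defines a random surface.

\bllt {\bf The Ginzburg--Landau surface}: Let $D=\{1,\dots,N-1\}^2$ with $N\ge3$. Functions on $D$ are extended by zero. For an edge $e=(x,x+e_i)$ with an endpoint in $D$, put $\nabla f(e)=f(x+e_i)-f(x)$. The surface is the random function $\phi:D\to\R$ with density proportional to
\[
\exp\Big\{-\sum_e V(\nabla\phi(e))\Big\}.
\]
We assume throughout that $V$ is even and $C^2$, that $0<\lambda\le V''\le\Lambda$, and that $V''$ is H\"older continuous with some exponent $\gamma\in(0,1]$. When $V(t)=bt^2/2$, the surface is the {\em Gaussian free field of stiffness $b$}. It plays the role of Brownian motion.

These surfaces reach heights of order $\log N$. We show that $\phi$ can be coupled with a free field with uniform error $\sqrt{\log N\log\log N}$, and that this rate cannot be improved in general. At the highest points the error in our coupling is of order one. From this we deduce that the centered maximum of $\phi$, and the point process of its high local maxima, converge in law.

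\subsection{The earlier approaches}
The proof in \cite{KMT} fixes the walk at its midpoint, then at the quarter points, and so on, and each stage couples two real random variables. Chatterjee \cite{Ch} obtained such univariate couplings by Stein's method. Krishnapur \cite{Kr} recast this as running two Markov chains together, and proposed reaching the Gaussian limit through the Cauchy criterion. The dyadic scheme does not carry over to surfaces, since cutting a square in half exposes about $N$ dependent variables. (The two-parameter KMT theorems, for which see Castelle \cite{Ca}, concern counts of independent points. That is a different problem.)

For surfaces, Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS} proved that smooth averages of the field converge to those of a free field with an effective stiffness. Miller \cite{Mi} treated bounded domains. Armstrong and Wu \cite{AW} and Armstrong and Dario \cite{AD} developed a quantitative homogenization theory for the model. We know of no earlier coupling with the free field in the maximum norm.

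For the free field, the centered maximum is tight \cite{BZ} and converges in law \cite{BDZ}, and Biskup and Louidor \cite{BL16,BL18} found the limit of the extremal process. For general $V$, Belius and Wu \cite{BW} found the leading order of the maximum. Wu and Zeitouni \cite{WZ} proved tightness along a subsequence, and Schweiger, Wu and Zeitouni \cite{SWZ} proved tightness. As far as we know, convergence in law has remained open.

\subsection{The theorems}
Constants $C,c>0$ depend only on $V$ and may change from line to line. We write $\|\cdot\|_p$ for the norm of $L^p(\P)$, always with $p\ge2$.

\begin{theorem}[KMT for surfaces]\label{thm:kmt}
There is $\ab=\ab(V)>0$ with the following property. For every $N$, the surface $\phi$ can be coupled with a free field $\psi$ of stiffness $\ab$ so that
\[
\|\phi(x)-\psi(x)\|_p\le C\sqrt{p\log p}\qquad\text{for all $x\in D$ and $p\ge2$.}
\]
Consequently, for $u\ge0$ and $\ell=\log N+u$,
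\[
\max_{x\in D}|\phi(x)-\psi(x)|\le C\sqrt{\ell\log(2\ell)}\quad\text{with probability at least }1-e^{-u}.
\]
\end{theorem}

\begin{theorem}[The rate is optimal]\label{thm:lower}
Suppose that $V'(t)-bt$ is bounded for some $b\ne\ab$. Then, under any couplings of $\phi$ with the free field $\psi$ of stiffness $\ab$,
\[
\P\Big\{\max_{x\in D}|\phi(x)-\psi(x)|\ge c\sqrt{\log N\log\log N}\Big\}\to1\qquad\text{as }N\to\infty.
\]
The hypothesis holds, with $b=1$, for $V(t)=\frac12t^2+\sqrt{1+t^2}$.
\end{theorem}

For the third theorem, let
\[
\alpha=\sqrt{8\pi\ab},\qquad m_N=\alpha^{-1}\big(4\log N-\tfrac32\log\log N\big).
\]
Fix $r_N\to\infty$ with $r_N/N\to0$, and let $|z|$ be the sup norm on $\Z^2$. For $f:D\to\R$, let $\mathcal L(f)$ be the set of $x\in D$ such that $f(x)\ge f(y)$ for all $y\in D$ with $|y-x|\le r_N$. Put
\[
\eta_N(f)=\sum_{x\in\mathcal L(f)}\delta_{(x/N,\;f(x)-m_N)} .
\]
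Point processes live on $[0,1]^2\times(-\infty,\infty]$ with the vague topology. Biskup and Louidor showed that $\eta_N(\psi)$ converges in law to a Poisson process $\Pi$ with random intensity $Z(dx)\otimes e^{-\alpha h}dh$. Here $Z$ is a random measure on $(0,1)^2$ whose total mass $|Z|$ is a.s.\ positive and finite. Let $\Pi_s$ be $\Pi$ with all heights raised by $s$.

\begin{theorem}[The extremes]\label{thm:max}
There is $s=s(V)\in\R$ such that $\eta_N(\phi)$ converges in law to $\Pi_s$. In particular, for every $u\in\R$,
\[
\lim_{N\to\infty}\P\Big\{\max_{x\in D}\phi(x)\le m_N+s+u\Big\}=\E\exp\big\{-\alpha^{-1}|Z|e^{-\alpha u}\big\}.
\]
\end{theorem}

Thus the potential affects the heights and positions of the highest peaks only through the two numbers $\ab$ and $s$.

\subsection{Our approach}
We use both ideas of \cite{Kr}. The two laws are stationary laws of Markov processes, which we run together, and we pass to the limit by the Cauchy criterion.

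Let $\nabla^*$ be the adjoint of $\nabla$, let $\Delta=-\nabla^*\nabla$, and let $H_t=e^{t\Delta}$. Let $B(\cdot,x)$, $x\in D$, be independent two-sided Brownian motions. For $s\in\R$ define $\phi_s(t)$ and $\psi_s(t)$, $t\ge s$, by
\begin{equation}\label{eq:langevin}
d\phi_s=-\nabla^*V'(\nabla\phi_s)\,dt+\sqrt2\,dB,\qquad d\psi_s=\ab\Delta\psi_s\,dt+\sqrt2\,dB,\qquad \phi_s(s)=\psi_s(s)=0.
\end{equation}
For fixed $N$, uniform convexity makes two solutions of the same equation approach each other exponentially fast. So the limits as $s\to-\infty$ exist and are stationary, and $\phi=\phi_{-\infty}(0)$ and $\psi=\psi_{-\infty}(0)$ have the required laws. This is our coupling. For $0\le T\le\infty$ put
\[
w_T=\phi_{-T}(0)-\psi_{-T}(0).
\]
Then $w_\infty=\phi-\psi$, and $w_T$ depends only on the increments of $B$ on $[-T,0]$. Each of the two terms in $w_T$ grows with $T$, but their difference converges, uniformly in $N$.

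\begin{theorem}\label{thm:cauchy}
For all $N$, all $x\in D$ and $1\le T\le T'\le\infty$,
\[
\|w_T(x)\|_p\le C\sqrt{p\log p},\qquad \|w_{T'}(x)-w_T(x)\|_p\le Cp^CT^{-c}.
\]
\end{theorem}

An {\em environment} is a measurable function $a(t,e)$ with values in $[\lambda,\Lambda]$. Let $P_a(t,x;s,y)$ be the solution of $\partial_tu=-\nabla^*a\nabla u$ in $D$ with $u(s)=\delta_y$. Theorem~\ref{thm:cauchy} rests on the following local limit theorem, which also defines $\ab$.

\begin{theorem}\label{thm:llt}
There is $\ab>0$ such that for all $N$, all $x,y\in D$, all $-\infty<s_0\le s$ and all $t\ge1$, the environment $a=V''(\nabla\phi_{s_0})$ satisfies
\[
\big\|P_a(s+t,x;s,y)-H_{\ab t}(x,y)\big\|_p\le Cp^Ct^{-1-c}.
\]
\end{theorem}

\subsection{About the proofs}

\subsubsection{About the proof of Theorem~\ref{thm:llt}}
Driving two Langevin equations with one noise goes back, for this model, to Funaki and Spohn \cite{FS}. Studying them through the parabolic equation above follows \cite{GOS,AD}. A qualitative local limit theorem of this kind is due to Andres and Taylor \cite{AT}. We need a rate, all moments, and uniformity up to the boundary.

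The gradient of the field forgets its past at a polynomial rate. So the dynamics can be restarted at regular times at small cost, after which the environment is independent from one block of time to the next. As for walks in i.i.d.\ space-time environments \cite{RS}, the fluctuations then form a martingale. No corrector is needed.

\subsubsection{Where the rate comes from}
A Gaussian fluctuation at space scales up to $r$ has variance of order $\log r$. Among $N^2$ sites there are some near which homogenization fails up to a scale $r$ that is a power of $\log N$. This produces $\sqrt{\log N\log\log N}$ in both bounds.

\subsubsection{About the proof of Theorem~\ref{thm:max}}
Bauerschmidt and Hofstetter \cite{BH} deduced the law of the maximum of the sine-Gordon field from a multiscale coupling with the free field, and we borrow that plan. In their setting the coupling error is bounded. Here it is unbounded, by Theorem~\ref{thm:lower}. We use instead that there are few high points, and that the recent noise is independent of the large-scale field which selects them.

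\subsubsection{Some shortcomings}
We use uniform convexity throughout, and we treat only the square with zero boundary values. The shift $s$ is obtained as a limit, and we have no formula for it.

\subsection{Outline of the rest of the paper}
Section~\ref{sec:deduce} deduces Theorems~\ref{thm:kmt} and~\ref{thm:cauchy} from Theorem~\ref{thm:llt}. Part~\ref{part:one} proves Theorem~\ref{thm:llt}. Part~\ref{part:two}, which uses Part~\ref{part:one} only through its conclusions, proves Theorems~\ref{thm:max} and~\ref{thm:lower}. Two auxiliary lemmas are stated in Section~\ref{sec:deduce} and proved in Section~\ref{sec:facts}.

\section{Proofs of Theorems~\ref{thm:kmt} and \ref{thm:cauchy} from Theorem~\ref{thm:llt}}\label{sec:deduce}

We write $|f|_q$ for $\ell^q$ norms and $\langle\cdot,\cdot\rangle$ for the $\ell^2$ inner product. A function on $D$ has a unique extension to $\Z^2$ that is odd under reflection in each line $x_i\in N\Z$. We call it the {\em odd extension}. For a large constant $C_0$ let
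\[
\Gamma_t(z)=\frac1{1+t}\exp\Big\{-\frac{|z|}{C_0\sqrt{1+t}}\Big\},\qquad\text{so that}\qquad|\Gamma_t|_1\le C,\quad|\Gamma_t|_2^2\le\frac C{1+t}.
\]
Inside $\Gamma_t$, an edge stands for either of its endpoints.

\begin{lemma}\label{lem:kernel}
There is $\beta\in(0,\frac12]$ such that, for every environment $a$, the function $u=P_a(s+t,\cdot\,;s,y)$ has the following properties.
\begin{enumerate}
\item[(a)] $0\le u(x)\le C\Gamma_t(x-y)$ and $|u|_1\le1$. This also holds with $D$ replaced by a subset.
\item[(b)] The odd extension satisfies $|u(x)-u(x')|\le C(1+t)^{-1-\beta}|x-x'|^{2\beta}$.
\item[(c)] $|\nabla u(e)|\le C(1+t)^{-\beta}\Gamma_t(e-y)$. If $x$ is within distance $S$ of $\partial D$, then $u(x)\le CS^{2\beta}(1+t)^{-\beta}\Gamma_t(x-y)$.
\item[(d)] $|\langle u,g\rangle-g(y)|\le C\sqrt{1+t}\,|\nabla g|_\infty$ for every function $g$ on $D$.
\end{enumerate}
\end{lemma}

The lemma also applies to $H_{bt}$ for $c\le b\le C$, after widening $[\lambda,\Lambda]$. The next lemma holds for $\psi_s$ as well as for $\phi_s$.

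\begin{lemma}\label{lem:dynamics}
Let $-\infty<s'\le s\le t$.
\begin{enumerate}
\item[(a)] $\|\phi_s(t,x)\|_p\le C\sqrt{p\log(2+t-s)}$.
\item[(b)] $\|\nabla\phi_{s'}(t,e)-\nabla\phi_s(t,e)\|_p\le C\sqrt p\,(1+t-s)^{-\beta/2}$.
\item[(c)] Let $\rho,S\ge1$ and $U=\{x\in D:|x-z|<\rho\}$. Let $\phi^U_s$ solve the first equation of \eqref{eq:langevin} in $U$, with zero values outside $U$. If $t-s\le S$ and $|x-z|\le\rho/2$, then
\[
\|\phi_s(t,x)-\phi_s^U(t,x)\|_p\le C\sqrt p\,S^2e^{-c\rho/\sqrt S}.
\]
\end{enumerate}
\end{lemma}

Differentiating \eqref{eq:langevin} with respect to the noise gives the Malliavin derivative
\begin{equation}\label{eq:deriv}
\mathsf D_{r,y}\,\phi_s(t,x)=\sqrt2\,P_a(t,x;r,y)\,\one_{s\le r\le t},\qquad a=V''(\nabla\phi_s).
\end{equation}
For $\psi_s$ the kernel is $H_{\ab(t-r)}$. Both fields are odd functions of $B$, so they are centered. We use Pisier's inequality \cite{Pi}: a centered Lipschitz functional $F$ of the noise satisfies
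\begin{equation}\label{eq:pisier}
\|F\|_p^2\le Cp\,\Big\|\int\sum_y(\mathsf D_{r,y}F)^2\,dr\Big\|_{p/2}\le Cp\int\Big\|\sum_y(\mathsf D_{r,y}F)^2\Big\|_p\,dr .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cauchy}]
We may take $T'$ finite and pass to the limit afterwards. Let $a_T=V''(\nabla\phi_{-T})$, and for $0\le t\le T$ let
\[
E_T(t)=\sum_y\big(P_{a_T}(0,x;-t,y)-H_{\ab t}(x,y)\big)^2 .
\]
Bound one factor of each square by $C\Gamma_t(x-y)$. Bounding the other factor either in the same way or by Theorem~\ref{thm:llt}, we get
\begin{equation}\label{eq:ET}
\|E_T(t)\|_p\le C\min\big\{(1+t)^{-1},\,p^Ct^{-1-c}\big\}.
\end{equation}
Use the first bound until $t$ is a large power of $p$, and the second afterwards. The integral over $t$ is then at most $C\log p$. By \eqref{eq:deriv} and \eqref{eq:pisier}, this is the first claim.

For the second claim we may assume that $T$ is large. Let $\kappa=\beta\gamma/4$. By \eqref{eq:ET}, the times $-t$ with $t\ge T^\kappa$ contribute at most $Cp^CT^{-c}$ to the integral in \eqref{eq:pisier} for $F=w_{T'}(x)-w_T(x)$. For $t\le T^\kappa$ the derivative of $F$ is $\sqrt2(P_{a_{T'}}-P_{a_T})(0,x;-t,y)$. Duhamel's formula and Lemma~\ref{lem:kernel}(a) give
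\[
\sum_y\big|(P_{a_{T'}}-P_{a_T})(0,x;-t,y)\big|\le C\int_0^t\sum_e|a_{T'}-a_T|(-r,e)\,\Gamma_r(e-x)\,dr .
\]
By Lemma~\ref{lem:dynamics}(b), the right side has $L^{2p}$ norm at most $Ct\sqrt p\,T^{-\beta\gamma/2}$. So these times contribute at most $CpT^{3\kappa-\beta\gamma}=CpT^{-\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kmt}]
The moment bound is the case $T=\infty$ of Theorem~\ref{thm:cauchy}. With $p=2\ell$, Markov's inequality shows that $|w_\infty(x)|$ exceeds $e\|w_\infty(x)\|_p$ with probability at most $e^{-2\ell}\le N^{-2}e^{-u}$. Sum over $x$.
\end{proof}

\part{Homogenization by restarting the dynamics}\label{part:one}

\section{The mean of the propagator over one block of time}

For a smooth function $g$ on $\R^2$, let $|\partial^jg|_\infty$ be the largest sup norm of its derivatives of order $j$.

\begin{lemma}\label{lem:mean}
For each large integer $S$ there is $b_S\in[c,C]$, not depending on $N$, with the following property. Let $a=V''(\nabla\phi_0)$, let $z\in D$ be at distance at least $S$ from $\partial D$, and let $g$ be smooth on $\R^2$. Then
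\[
\Big|\E\sum_{x\in D}P_a(S,x;0,z)g(x)-g(z)-Sb_S\Delta g(z)\Big|\le CS^{3/2}|\partial^3g|_\infty+Ce^{-c\sqrt S}|g|_\infty .
\]
\end{lemma}

\begin{proof}
Let $U=\{x:|x-z|<S\}\subset D$ and $a^U=V''(\nabla\phi^U_0)$. Let $v(s)$ be the solution of the linear equation in $U$ with environment $a^U$ and $v(0)=\delta_z$, extended by zero.

We compare $v$ with $P_a$ through the defect $f=\partial_sv+\nabla^*a\nabla v$ in $D$. Where $|x-z|\le S/2-1$, we have $f=\nabla^*(a-a^U)\nabla v$. There $\E|a-a^U|\le Ce^{-c\sqrt S}$, by Lemma~\ref{lem:dynamics}(c) with $\rho=S$. Elsewhere $|f(s,x)|\le C\Gamma_s(x-z)$. Since propagators are contractions of $\ell^1$, Duhamel's formula gives
\[
\E\big|P_a(S,\cdot\,;0,z)-v(S)\big|_1\le\E\int_0^S|f(s)|_1\,ds\le Ce^{-c\sqrt S}.
\]

Let $K(h)=\E\,v(S,z+h)$. This function depends on neither $z$ nor $N$. Because $V$ is even, it is invariant under the symmetries of the square. By Lemma~\ref{lem:kernel}(a), $K\le C\Gamma_S$, and the mass that leaves $U$ by time $S$ is at most $Ce^{-c\sqrt S}$. Define
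\[
b_S=\frac1{2S}\sum_hh_1^2K(h).
\]
The bound $K\le C\Gamma_S$ gives $b_S\le C$. Since $K\le C/S$ and $K$ has mass at least $\frac12$, we also have $b_S\ge c$.

Now expand $g(z+h)$ to second order. By symmetry, the linear and mixed terms vanish when summed against $K$. The remaining quadratic term is $Sb_S(\partial_1^2+\partial_2^2)g(z)$, which differs from $Sb_S\Delta g(z)$ by at most $CS|\partial^3g|_\infty$. The remainder is at most $CS^{3/2}|\partial^3g|_\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:llt}}

We may assume that $s=0$ and that $t$ is large. Write $u(r)=P_a(r,\cdot\,;0,y)$. Fix
\[
\eps=\frac\beta{10},\qquad\delta=\frac{\eps\beta\gamma}{12},\qquad\tau=t^{1-\delta},
\]
and let $S$ be any integer in $[t^\eps,2t^\eps]$. Put $Q_r=H_{b_Sr}$. We first prove that
\begin{equation}\label{eq:goal}
\|u(t,x)-Q_t(x,y)\|_p\le Cp^Ct^{-1-c}.
\end{equation}
Call a term {\em negligible} if it obeys this bound.

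The eigenfunctions of $\Delta$ are products of sines, and the eigenvalue of $-\Delta$ with index $k\in D$ is comparable to $|k|^2/N^2$. The sine series extends $Q_r(x,\cdot)$ smoothly to $\R^2$. It shows that, for $r\ge1$ and $j\le3$,
\begin{equation}\label{eq:smooth}
|\partial^jQ_r(x,\cdot)|_\infty\le Cr^{-1-j/2},\qquad|\partial_r^jQ_r(x,\cdot)|_\infty\le Cr^{-1-j},\qquad|\nabla Q_r(x,\cdot)|_2\le Cr^{-1}.
\end{equation}

\para{Step-1, a smooth test function}
For $0\le r\le t$ let
\[
g(r)=Q_{\tau+t-r}(x,\cdot),\qquad I(r)=\langle u(r),g(r)\rangle .
\]
Then $I(0)=Q_{t+\tau}(x,y)$ is within $C\tau t^{-2}$ of $Q_t(x,y)$. Also $I(t)$ is the average of the odd extension of $u(t)$ against the heat kernel of $\Z^2$ at time $b_S\tau$, centered at $x$. By Lemma~\ref{lem:kernel}(b), it is within $Ct^{-1}(\tau/t)^\beta$ of $u(t,x)$. So it suffices to show that $I(t)-I(0)$ is negligible.

For $r<r'$, we have $I(r')-I(r)=\langle u(r),(K^*-Q_{r'-r})g(r')\rangle$, where $K$ is the propagator from $r$ to $r'$ in the environment $a$. Hence, by Lemma~\ref{lem:kernel}(d),
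\begin{equation}\label{eq:crude}
|I(r')-I(r)|\le C\sqrt{1+r'-r}\;|\nabla g(r')|_\infty .
\end{equation}

\para{Step-2, blocks of time}
Take an offset $\theta\in[0,S)$. Let $t_k=\tau+\theta+kS$, and define $n$ by $t_n\le t<t_{n+1}$. By \eqref{eq:smooth} and \eqref{eq:crude}, the changes of $I$ over $[0,t_0]$ and $[t_n,t]$ are at most $C\sqrt\tau\,t^{-3/2}$ and $C\sqrt S\,\tau^{-3/2}$. Both are negligible.

On $[t_k,t_{k+1})$ define the restarted environment $\tilde a=V''(\nabla\phi_{t_k})$. Let $K_k$ and $\tilde K_k$ be the propagators over this block in the environments $a$ and $\tilde a$. Write $u_k=u(t_k)$ and $g_k=g(t_{k+1})$. Then $I(t_{k+1})-I(t_k)=R_k+M_k+A_k$, where
\[
R_k=\langle u_k,(K_k-\tilde K_k)^*g_k\rangle,\quad M_k=\langle u_k,(\tilde K_k-\E\tilde K_k)^*g_k\rangle,\quad A_k=\langle u_k,(\E\tilde K_k^*-Q_S)g_k\rangle .
\]

Let $v$ solve the backward equation $\partial_rv=\nabla^*\tilde a\nabla v$ on the block, with $v(t_{k+1})=g_k$. Thus $v(t_k)=\tilde K_k^*g_k$. We have
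\[
-\frac d{dr}|v-g_k|_2^2=-2\langle\tilde a\nabla v,\nabla v-\nabla g_k\rangle\le-\lambda|\nabla v|_2^2+\Lambda|\nabla g_k|_2^2 .
\]
Integrating and using \eqref{eq:smooth},
\begin{equation}\label{eq:energy}
\int_{t_k}^{t_{k+1}}|\nabla v|_2^2\,dr\le CS|\nabla g_k|_2^2\le CS\tau^{-2}.
\end{equation}

\para{Step-3, the cost of restarting}
Differentiating $\langle u(r),v(r)\rangle$ gives
\[
R_k=-\int_{t_k}^{t_{k+1}}\langle(a-\tilde a)\nabla u,\nabla v\rangle\,dr .
\]
By Cauchy--Schwarz and \eqref{eq:energy},
\[
\Big|\sum_{k<n}R_k\Big|^2\le Ct\tau^{-2}\int_{t_0}^{t_n}|(a-\tilde a)\nabla u|_2^2\,dr .
\]
The two environments are far apart just after a restart, which is why we average over $\theta$. For fixed $r$, the time since the last restart is then uniform on $[0,S)$. So
\begin{equation}\label{eq:avg}
\frac1S\int_0^S\Big|\sum_{k<n}R_k\Big|^2d\theta\le Ct\tau^{-2}\int_\tau^t\sum_eX(r,e)\,|\nabla u(r,e)|^2\,dr,
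\end{equation}
where
\[
X(r,e)=\frac1S\int_0^S\big|V''(\nabla\phi_{s_0}(r,e))-V''(\nabla\phi_{r-\sigma}(r,e))\big|^2d\sigma .
\]
By Lemma~\ref{lem:dynamics}(b), $\|X(r,e)\|_p\le Cp\,\zeta^2$ with $\zeta=S^{-\beta\gamma/2}$.

Choose a constant $q\ge1$ so large that $\zeta^q\le1/t$, and use $X\le\zeta+\zeta(X/\zeta)^q$. For the first term we use the energy inequality
\[
\int_\tau^t|\nabla u|_2^2\,dr\le\frac{|u(\tau)|_2^2}{2\lambda}\le\frac C\tau .
\]
For the second we use $\|(X/\zeta)^q\|_p\le Cp^q/t$, together with the deterministic bound on $|\nabla u|$ in Lemma~\ref{lem:kernel}(c). The square of that bound, summed over $e$ and integrated over $r$, is at most $C$. Hence the integral on the right of \eqref{eq:avg} has $L^p$ norm at most $Cp^q\zeta/\tau$. The average of $|\sum_kR_k|$ over $\theta$ therefore has $L^p$ norm at most
\[
Cp^{q/2}\zeta^{1/2}t^{1/2}\tau^{-3/2}\le Cp^{q/2}\,t^{-1-\eps\beta\gamma/8},
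\]
which is negligible.

\para{Step-4, the martingale}
Fix $\theta$. The function $u_k$ is determined by the noise before $t_k$, while $\tilde K_k$ is determined by the noise in $[t_k,t_{k+1}]$. So the $M_k$ are martingale differences. Lemma~\ref{lem:kernel}(c) gives $|\nabla u_k|_2\le C\tau^{-1/2-\beta}$. With \eqref{eq:energy},
\[
|\langle u_k,\tilde K_k^*g_k-g_k\rangle|=\Big|\int_{t_k}^{t_{k+1}}\langle\nabla u_k,\tilde a\nabla v\rangle\,dr\Big|\le CS\tau^{-3/2-\beta}.
\]
Since $M_k$ is this inner product minus its conditional mean, it obeys the same bound. There are at most $t/S$ blocks, so Azuma's inequality gives
\[
\Big\|\sum_{k<n}M_k\Big\|_p\le C\sqrt{pSt}\;\tau^{-3/2-\beta}\le C\sqrt p\;t^{-1-\beta+\eps/2+2\delta}.
\]
This is negligible.

\para{Step-5, the mean}
At sites at distance at least $S$ from $\partial D$, Lemma~\ref{lem:mean} and \eqref{eq:smooth} show that both $\E\tilde K_k^*g_k$ and $Q_Sg_k$ equal $g_k+Sb_S\Delta g_k$, up to an error $CS^{3/2}\tau^{-5/2}$. At the other sites, Lemma~\ref{lem:kernel}(d) bounds their difference by $C\sqrt S\,\tau^{-3/2}$. By Lemma~\ref{lem:kernel}(c), those sites carry $u_k$-mass at most $CS^{1+2\beta}\tau^{-1/2-\beta}$. Since $|u_k|_1\le1$,
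\[
\sum_{k<n}|A_k|\le CtS^{1/2}\tau^{-5/2}+CtS^{1/2+2\beta}\tau^{-2-\beta}\le Ct^{-1-\beta/2}.
\]
The quantity $I(t)-I(0)$ does not depend on $\theta$. Averaging its decomposition over $\theta$ and using Steps 2--5 proves \eqref{eq:goal}.

\para{Step-6, the constant}
For $t=2^{j/\eps}$, both $S=2^j$ and $S=2^{j+1}$ are allowed in \eqref{eq:goal}. Take $x=y$ at the center of $D$ and let $N\to\infty$. Then $H_{bt}(x,x)$ tends to $(4\pi bt)^{-1}+O(t^{-2})$. Comparing the two cases of \eqref{eq:goal} gives
\[
|b_{2^j}-b_{2^{j+1}}|\le C2^{-cj}.
\]
So $b_{2^j}$ is a Cauchy sequence, and we define $\ab$ to be its limit. For general $t$, take $S$ to be a power of two. Then $|b_S-\ab|\le Ct^{-c}$, and \eqref{eq:smooth} gives $|Q_t(x,y)-H_{\ab t}(x,y)|\le Ct^{-1-c}$. \qed

\part{The highest points and the optimal rate}\label{part:two}

\section{The coupling error at high points}

We use three published facts about the free field $\psi$.
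\begin{enumerate}
\item[(G1)] There is $\kappa>0$ such that, for all $N$ and $t\ge1$, the set $\{x:\psi(x)\ge m_N-t\}$ has more than $e^{\kappa t}$ points with probability at most $Ce^{-ct}$ \cite[Section 4]{BL16}.
\item[(G2)] Fix $K$. The probability that there are $x,y$ with $\psi(x),\psi(y)\ge m_N-K$ and $r\le|x-y|\le N/r$ tends to zero as $N\to\infty$ and then $r\to\infty$ \cite[Theorem 1.1]{DZ}.
\item[(G3)] Mark the point of $\eta_N(\psi)$ coming from $y\in\mathcal L(\psi)$ with the shape $(\psi(y)-\psi(y+z))_{z\in\Z^2}$. The marked process converges in law to $\Pi$ with i.i.d.\ marks, whose law $\nu$ is carried by $[0,\infty)^{\Z^2}$ with the product topology \cite[Theorem 2.1]{BL18}. In particular, $\max\psi-m_N$ is tight.
\end{enumerate}

Call $d(x)=\max\{m_N-\psi(x),0\}$ the {\em depth} of $x$. The next lemma says that, for a function of the recent noise, the depth takes the place of $\log N$ in a union bound.

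\begin{lemma}\label{lem:sieve}
Let $j\ge1$ and $A,\sigma>0$. Let $Y$ be a random function on $D$ with $\|Y(x)\|_p\le\sigma p^A$ for all $x$ and $p$. Suppose that $Y$ is either independent of $\psi$ or determined by the increments of $B$ on $[-2^j,0]$. Then, outside an event of probability $Ce^{-cj}$,
\[
|Y(x)|\le C_A\,\sigma\,(j\vee d(x))^A\qquad\text{for all }x\in D.
\]
\end{lemma}

\begin{proof}
Let $h$ be any field, independent of $Y$, that satisfies (G1) with $2e^{\kappa t}$ in place of $e^{\kappa t}$. Put $d_h=m_N-h$. For an integer $t\ge j$ and $p=(\kappa+2)t$, we have $\P\{|Y(x)|>e\sigma p^A\}\le e^{-p}$. Condition on $h$, take a union bound over $\{x:d_h(x)\le t\}$, and sum over $t\ge j$. Outside an event of probability $Ce^{-cj}$, we get
\begin{equation}\label{eq:sieve}
|Y(x)|\le C_A\,\sigma\,(j\vee d_h(x))^A\qquad\text{for all }x\in D.
\end{equation}
Taking $h=\psi$ settles the independent case.

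In the other case let $T=2^j$ and
\[
h=\psi-\psi_{-T}(0)=H_{\ab T}\psi_{-\infty}(-T).
\]
This field is independent of the noise on $[-T,0]$. The field $\psi_{-T}(0)$ has the same law as its negative. So, given $h$, with probability at least $\frac12$ it is nonnegative on at least half of $\{d_h\le t\}$. Hence (G1) for $\psi$ implies the required bound for $h$, and \eqref{eq:sieve} holds.

By Lemma~\ref{lem:dynamics}(a), we may also apply \eqref{eq:sieve} to $\psi_{-T}(0)$, with $A=\frac12$ and $\sigma=C\sqrt j$. This gives $d_h\le d+C\sqrt{j(j\vee d_h)}$ everywhere. Therefore $j\vee d_h\le C(j\vee d)$, and the lemma follows from \eqref{eq:sieve}.
\end{proof}

\begin{lemma}\label{lem:high}
Let $J\ge1$. Outside an event of probability $Ce^{-cJ}$, the following hold for all $x\in D$ and all $j\in\{J,J+1,\dots,\infty\}$:
\[
|w_\infty(x)-w_{2^j}(x)|\le C2^{-cj}(1+d(x))^C,\qquad|w_{2^j}(x)|\le\tfrac12d(x)+CJ .
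\]
\end{lemma}

\begin{proof}
For each finite $j\ge J$, apply Lemma~\ref{lem:sieve} to $w_{2^{j+1}}-w_{2^j}$, using Theorem~\ref{thm:cauchy}, and to $w_{2^j}$, using Lemma~\ref{lem:dynamics}(a). Outside an event of probability $Ce^{-cJ}$, for all such $j$ and at all sites,
\[
|w_{2^{j+1}}-w_{2^j}|\le C2^{-cj}(j\vee d)^C,\qquad|w_{2^j}|\le C\sqrt{j(j\vee d)}.
\]
Summing the first bound proves the first claim.

For the second claim let $j_x=J\vee\lceil C_1\log(2+d(x))\rceil$, with $C_1$ a large constant. For $j\le j_x$ use the second bound. By the first claim, passing from $j_x$ to any larger $j$ changes $w_{2^j}(x)$ by at most $C$. So in all cases
\[
|w_{2^j}(x)|\le C\sqrt{j_x(j_x\vee d(x))}+C\le\tfrac14d(x)+Cj_x\le\tfrac12d(x)+CJ .\qedhere
\]
\end{proof}

On the event of Lemma~\ref{lem:high}, for every $L\ge0$ and $J\le j\le\infty$,
\begin{equation}\label{eq:shallow}
\psi(x)+w_{2^j}(x)\ge m_N-L\quad\text{implies}\quad d(x)\le2L+CJ .
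\end{equation}
With (G1) and (G3), this shows that $\max\phi-m_N$ is tight from above, and that the number of sites where $\phi\ge m_N-L$ is tight for each $L$. Evaluating $\phi$ at the maximizer of $\psi$ shows that $\max\phi-m_N$ is tight from below.

\section{Proof of Theorem~\ref{thm:max}}

Fix $L\ge1$ and $0<\eps<\frac14$. Call an event {\em likely} if its probability is at least $1-C\eps$ for all large $N$. For a field $f$ write $f^L=\max\{f,m_N-L\}$.

\para{Step-1, cutting off the error in time}
Choose $J$ with $e^{-cJ}\le\eps$ in Lemma~\ref{lem:high}. By \eqref{eq:shallow} and the first claim of that lemma, there is $T=2^j$, not depending on $N$, for which it is likely that
\begin{equation}\label{eq:stepone}
|\phi^L-(\psi+w_T)^L|_\infty\le\eps .
\end{equation}
Let $\psi'=\psi_{-\infty}(-T)$ and $\xi=\phi_{-T}(0)$. These fields are independent, $\psi'$ is a free field of stiffness $\ab$, and
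\[
\psi+w_T=H_{\ab T}\psi'+\xi .
\]

\para{Step-2, cutting off the error in space}
Let $d'$ be the depth with respect to $\psi'$, and let $\omega=\sqrt{1+d'}$. The constants $K_i$ below may depend on $L,\eps,T$, but not on $N$ or on the parameter $\rho$. Write
\[
\psi'=\psi_{-T-2^J}(-T)+\sum_{i\ge J}\big(\psi_{-T-2^{i+1}}(-T)-\psi_{-T-2^i}(-T)\big).
\]
By Lemma~\ref{lem:dynamics}(b), the gradient of the first term has $L^p$ norm at most $C\sqrt p$, and that of the $i$th summand has norm at most $C\sqrt p\,2^{-ci}$. Apply Lemma~\ref{lem:sieve}, shifted in time, to each term. We find it is likely that $|\nabla\psi'(e)|\le K_1\omega(x)$ whenever $x\in D$ is an endpoint of $e$. Then $\omega$ increases by at most $K_1/2$ along an edge. Consequently
\begin{equation}\label{eq:growth}
|\psi'(x')-\psi'(x)|\le K_2n^2\omega(x)
\end{equation}
whenever $x'\in D\cup\partial D$ can be reached from $x\in D$ in $n$ steps.

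Now $H_{\ab T}\psi'(x)=\mathrm E_x\psi'(X)$. Here $X$ is the position at time $T$ of a simple random walk with total jump rate $4\ab$, stopped on $\partial D$, and $\mathrm E_x$ averages over the walk only. Let $n$ be the number of times its Poisson clock rings. For an integer $\rho\ge1$ put
\[
\chi(x)=\mathrm E_x\big[\psi'(X)\one_{n\le\rho}+\psi'(x)\one_{n>\rho}\big]+\xi^\rho(x),
\]
where $\xi^\rho(x)=\phi^U_{-T}(0,x)$ with $U=\{y\in D:|y-x|<\rho\}$.

Use \eqref{eq:growth} for the terms involving $\psi'$. For $\xi$ and $\xi-\xi^\rho$, use Lemma~\ref{lem:dynamics}(a),(c) and the independent case of Lemma~\ref{lem:sieve}. For each $\rho$ it is then likely that, at all sites,
\[
|\psi+w_T-\psi'|\le K_3\,\omega,\qquad|\psi+w_T-\chi|\le K_3\,\eps_\rho\,\omega,
\]
where $\eps_\rho\le1$ does not depend on $N$ and tends to zero as $\rho\to\infty$.

At a site where $\psi+w_T$ or $\chi$ is at least $m_N-L$, this gives $d'\le L+2K_3\sqrt{1+d'}$. Hence $d'\le K_4$ there. Fix $\rho$ so that $K_3\eps_\rho\sqrt{1+K_4}\le\eps$. With \eqref{eq:stepone}, it is likely that
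\begin{equation}\label{eq:steptwo}
|\phi^L-\chi^L|_\infty\le2\eps\qquad\text{and}\qquad\{\chi\ge m_N-L\}\subset\{d'\le K_4\}.
\end{equation}

\para{Step-3, the clusters}
By (G2) we can fix $r$ so that it is likely that any two sites of $\{d'\le K_4\}$ are at distance less than $r$ or more than $N/r$. For large $N$ we have $2r<r_N<N/r$. The set then splits into clusters of diameter less than $r$, at mutual distance more than $r_N$. Each cluster contains exactly one point of $\mathcal L(\psi')$, namely its highest point for $\psi'$. (Ties have probability zero.) For $K\ge K_4$ define
\[
\tilde\eta_{N,K}=\sum_{y\in\mathcal L(\psi'),\ d'(y)\le K}\delta_{(y/N,\;\psi'(y)+\Theta_y-m_N)},\qquad\Theta_y=\max_{|x-y|\le r}\chi(x)-\psi'(y).
\]
If $y\in\mathcal L(\psi')$ has $d'(y)>K_4$, then no site within distance $r$ of $y$ has $d'\le K_4$. By \eqref{eq:steptwo}, such a $y$ gives a point below level $-L$. Also by \eqref{eq:steptwo}, every site where $\phi>m_N-L+2\eps$ lies in a cluster. A cluster that contains such a site contains exactly one point of $\mathcal L(\phi)$, namely its highest point for $\phi$. So the following statement is likely.

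\begin{quote}
$(*)$ For every $K\ge K_4$, there is a partial matching between the points of $\eta_N(\phi)$ and $\tilde\eta_{N,K}$. It covers all points of both processes above level $1-L$, and matched points differ by at most $2\eps$ in each coordinate.
\end{quote}

We next find the limit of $\tilde\eta_{N,K}$. The measure $Z$ is carried by the open square. So, with probability tending to one, the sites $y$ in the sum are at distance more than $r+\rho$ from $\partial D$. Near such sites, $\chi(x)=\sum_z\pi(z)\psi'(x+z)+\xi^\rho(x)$ for a fixed, finitely supported probability vector $\pi$. The sites $y$ are more than $r_N$ apart. Therefore, given $\psi'$, the arrays $(\xi^\rho(y+z))_{|z|\le r}$ are i.i.d., with a law that does not depend on $N$.

By (G3), $\tilde\eta_{N,K}$ converges in law to the process obtained by keeping the points of $\Pi$ above level $-K$ and raising them by i.i.d.\ copies of
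\[
\Theta=\max_{|z|\le r}\Big(\xi^\rho(z)-\sum_{z'}\pi(z')\,W(z+z')\Big).
\]
Here $W$ has law $\nu$, and $(\xi^\rho(z))_{|z|\le r}$ is an independent copy of the array above. Since $W\ge0$ and $\xi^\rho$ has Gaussian tails, $0<\E e^{\alpha\Theta}<\infty$. Raising all points of $\Pi$ in this way multiplies its intensity by $\E e^{\alpha\Theta}$. Thus, as $N\to\infty$ and then $K\to\infty$,
\begin{equation}\label{eq:shift}
\tilde\eta_{N,K}\ \text{converges in law to}\ \Pi_{s(L,\eps)},\qquad s(L,\eps)=\alpha^{-1}\log\E e^{\alpha\Theta}.
\end{equation}

\para{Step-4, removing the cutoffs}
Take $L_i\to\infty$ and $\eps_i\to0$, and let $s_i=s(L_i,\eps_i)$. Let $\mathcal M$ be the largest height in $\Pi$. We know that $\max\phi-m_N$ is tight. So by $(*)$ and \eqref{eq:shift}, the L\'evy distance between the laws of $\max\phi-m_N$ and $\mathcal M+s_i$ tends to zero as $N\to\infty$ and then $i\to\infty$.

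It follows that the L\'evy distance between the laws of $\mathcal M+s_i$ and $\mathcal M+s_{i'}$ tends to zero as $i,i'\to\infty$. Hence $s_i$ converges to some $s\in\R$, and $\max\phi-m_N$ converges in law to $\mathcal M+s$. The distribution function of $\mathcal M$ is $\E\exp\{-\alpha^{-1}|Z|e^{-\alpha u}\}$, which gives the formula in the theorem.

Finally, let $f\ge0$ be continuous with compact support. The number of points of $\eta_N(\phi)$ above any fixed level is tight. So $(*)$ shows that $\int f\,d\eta_N(\phi)-\int f\,d\tilde\eta_{N,K}$ is small in probability when $i$ is large, uniformly in $K\ge K_4$ and large $N$. By \eqref{eq:shift} and $s_i\to s$, the variable $\int f\,d\eta_N(\phi)$ converges in law to $\int f\,d\Pi_s$. \qed

\section{The optimal rate: proof of Theorem~\ref{thm:lower}}

Large gradients feel the stiffness $b$ rather than $\ab$. We detect this with the functional
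\[
\Phi(f)=\max_{x\in D}\,(f-H_Rf)(x),\qquad R=\sqrt{\log N}.
\]
It satisfies $|\Phi(f)-\Phi(f')|\le2|f-f'|_\infty$. It is enough to show that $\Phi(\phi)$ and $\Phi(\psi)$ concentrate around well separated values.

\para{Step-1, the free field}
Let $\psi^1$ be the free field of stiffness one. The covariance of $\psi^1-H_R\psi^1$ is
\[
(I-H_R)^2(-\Delta)^{-1}=\int_0^R(H_t-H_{t+R})\,dt .
\]
All variances are at most $C\log R$. At distance at least $N/4$ from $\partial D$ they are at least $c\log R$. Covariances at distance at least $\sqrt N$ tend to zero. Sudakov's minoration, applied on a grid of spacing $\lceil\sqrt N\rceil$ in the middle of $D$, gives
\[
\mu_N:=\E\Phi(\psi^1)\ge c\sqrt{\log N\log\log N}.
\]
By Gaussian concentration, $\Phi(\psi^1)/\mu_N\to1$ in probability. By scaling, $\Phi(\psi)/\mu_N\to\ab^{-1/2}$.

\para{Step-2, the surface}
Let $\psi^b$ be the stationary solution of the second equation in \eqref{eq:langevin} with $b$ in place of $\ab$, driven by the same noise. The function $F=V'(\nabla\phi_{-\infty})-b\nabla\phi_{-\infty}$ is bounded by hypothesis, and
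\[
\phi-\psi^b(0)=-\int_0^\infty H_{bt}\nabla^*F(-t)\,dt .
\]
We use the standard bounds $|\nabla H_t(x,\cdot)|_1\le C(1+t)^{-1/2}$ and $|\nabla\partial_tH_t(x,\cdot)|_1\le C(1+t)^{-3/2}$, which pass from $\Z^2$ to $D$ by the method of images. They give the deterministic estimate
\[
\big|(I-H_R)(\phi-\psi^b(0))\big|_\infty\le C\int_0^\infty\min\{t^{-1/2},Rt^{-3/2}\}\,dt\le C\sqrt R=o(\mu_N).
\]
Hence $\Phi(\phi)/\mu_N\to b^{-1/2}$ in probability. This and the conclusion of Step-1 are statements about the marginal laws. So under any coupling,
\[
2|\phi-\psi|_\infty\ge\big(|b^{-1/2}-\ab^{-1/2}|-o(1)\big)\mu_N
\]
with probability tending to one.

\para{Step-3, the example}
For $V(t)=\frac12t^2+\sqrt{1+t^2}$, the function $V'(t)-t$ is bounded and $V''>1$ everywhere. We show that $\ab>1$. Let $x$ be a central site, $G=(-\Delta)^{-1}\delta_x$ and $a=V''(\nabla\phi)$. The Brascamp--Lieb inequality \cite{BrL}, followed by Thomson's principle for the flow $\nabla G$, gives
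\[
\E\phi(x)^2\le\E\langle\delta_x,(\nabla^*a\nabla)^{-1}\delta_x\rangle\le\sum_e\E\Big[\frac1{a(e)}\Big]\,\nabla G(e)^2 .
\]
By Lemma~\ref{lem:dynamics}(b) with $s=t$, the gradients $\nabla\phi(e)$ are tight uniformly in $e$ and $N$. So $\E[1/a(e)]\le1-c$, and $\E\phi(x)^2\le(1-c)G(x)$. On the other hand $G(x)\to\infty$, and Theorem~\ref{thm:kmt} gives $\E\phi(x)^2\sim G(x)/\ab$. Hence $\ab>1$. \qed

\section{Some facts about heat kernels and the dynamics}\label{sec:facts}

We use the Nash--Aronson estimates for $\partial_tu=-\nabla^*a\nabla u$ on $\Z^2$, with an arbitrary time-dependent environment in $[\lambda,\Lambda]$; see \cite[Appendix B]{GOS} and \cite{DD}. They are the following two statements, with constants depending only on $\lambda$ and $\Lambda$.
\begin{itemize}
\item The heat kernel over a time $t$ is at most $C\Gamma_t(x-y)$.
\item There is $\beta\in(0,\frac12]$ such that every bounded solution on $[0,t]\times\Z^2$ satisfies
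\[
|u(t,x)-u(t,x')|\le C\big(|x-x'|^2/(1+t)\big)^{2\beta}\sup|u| .
\]
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Extend $a$ to all edges of $\Z^2$ by even reflection in the lines $x_i\in N\Z$, with the value $\lambda$ on edges that lie in these lines. The kernel on $\Z^2$ conserves mass and dominates the kernel of any subset. This gives (a).

The odd extension of a solution in $D$ solves the equation on $\Z^2$. Apply the H\"older estimate on the second half of the time interval, where the solution is at most $C/(1+t)$. We get
\[
|u(x)-u(x')|\le\frac C{1+t}\min\Big\{1,\Big(\frac{|x-x'|^2}{1+t}\Big)^{2\beta}\Big\},
\]
which implies (b). Taking the geometric mean of this bound and (a), and doubling $C_0$, gives (c). For the second part of (c), take $x'$ to be a nearest point of $\partial D$.

For (d), the function $\langle u,g\rangle$ of $(s,y)$ solves the backward equation, and so does its odd extension. Hence $\langle u,g\rangle$ is the average of the odd extension of $g$ against the kernel on $\Z^2$. That extension has gradient at most $|\nabla g|_\infty$, and the kernel has first moment about $y$ at most $C\sqrt{1+t}$.
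\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dynamics}]
Part (a) follows from \eqref{eq:deriv}, \eqref{eq:pisier} and $|\Gamma_t|_2^2\le C/(1+t)$.

For (b), the difference $u=\phi_{s'}-\phi_s$ solves the linear equation after time $s$, in the environment
\[
a=\int_0^1V''\big(\nabla\phi_s+\theta\nabla u\big)\,d\theta,
\]
with $u(s)=\phi_{s'}(s)$. By Lemma~\ref{lem:kernel}(c),
\[
|\nabla u(t,e)|\le C(1+t-s)^{-\beta}\sum_y\Gamma_{t-s}(e-y)\,|\phi_{s'}(s,y)| .
\]
If $s-s'\le1+t-s$, then part (a) and Minkowski's inequality give (b). In general, pass from $s$ to $s'$ through intermediate starting times at which $1+t-s$ doubles, and sum the resulting geometric series.

For (c), the function $u=(\phi_s-\phi_s^U)\one_U$ solves a linear equation of the same kind in $U$. It starts from zero and has the source $-\nabla^*a\nabla(\phi_s\one_{D\setminus U})$. The source is supported on sites adjacent to $D\setminus U$, and by (a) its $L^p$ norm at each site is at most $C\sqrt{p\log(2+S)}$. Duhamel's formula and Lemma~\ref{lem:kernel}(a) give
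\[
\|u(t,x)\|_p\le C\sqrt{p\log(2+S)}\int_0^S\sum_{|h|\ge\rho/2-1}\Gamma_r(h)\,dr\le C\sqrt p\,S^2e^{-c\rho/\sqrt S}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} S. Andres and P. A. Taylor, Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model, {\em J. Stat. Phys.} 182 (2021).

\bibitem{AD} S. Armstrong and P. Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, {\em Electron. J. Probab.} 29 (2024).

\bibitem{AW} S. Armstrong and W. Wu, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, {\em Comm. Pure Appl. Math.} 75 (2022).

\bibitem{BH} R. Bauerschmidt and M. Hofstetter, Maximum and coupling of the sine-Gordon field, {\em Ann. Probab.} 50 (2022).

\bibitem{BW} D. Belius and W. Wu, Maximum of the Ginzburg--Landau fields, {\em Ann. Probab.} 48 (2020).

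\bibitem{BL16} M. Biskup and O. Louidor, Extreme local extrema of two-dimensional discrete Gaussian free field, {\em Comm. Math. Phys.} 345 (2016).

\bibitem{BL18} M. Biskup and O. Louidor, Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field, {\em Adv. Math.} 330 (2018).

\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field, {\em Comm. Pure Appl. Math.} 69 (2016).

\bibitem{BZ} M. Bramson and O. Zeitouni, Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field, {\em Comm. Pure Appl. Math.} 65 (2012).

\bibitem{BrL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, {\em J. Funct. Anal.} 22 (1976).

\bibitem{Ca} N. Castelle, Improvement of two Hungarian bivariate theorems, arXiv:0906.3952.

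\bibitem{Ch} S. Chatterjee, A new approach to strong embeddings, {\em Probab. Theory Related Fields} 152 (2012).

\bibitem{DD} T. Delmotte and J.-D. Deuschel, On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model, {\em Probab. Theory Related Fields} 133 (2005).

\bibitem{DZ} J. Ding and O. Zeitouni, Extreme values for two-dimensional discrete Gaussian free field, {\em Ann. Probab.} 42 (2014).

\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, {\em Comm. Math. Phys.} 185 (1997).

\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations for $\nabla\phi$ interface model, {\em Ann. Probab.} 29 (2001).

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, II, {\em Z. Wahrsch. Verw. Gebiete} 32 (1975) and 34 (1976).

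\bibitem{Kr} M. Krishnapur, One idea and two proofs of the KMT theorems, arXiv preprint (2020).

\bibitem{Mi} J. Miller, Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain, {\em Comm. Math. Phys.} 308 (2011).

\bibitem{NS} A. Naddaf and T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, {\em Comm. Math. Phys.} 183 (1997).

\bibitem{Pi} G. Pisier, Probabilistic methods in the geometry of Banach spaces, in {\em Lecture Notes in Math.} 1206, Springer (1986).

\bibitem{RS} F. Rassoul-Agha and T. Sepp\"al\"ainen, An almost sure invariance principle for random walks in a space-time random environment, {\em Probab. Theory Related Fields} 133 (2005).

\bibitem{SWZ} F. Schweiger, W. Wu and O. Zeitouni, Tightness of the maximum of Ginzburg--Landau fields, arXiv preprint (2024).

\bibitem{WZ} W. Wu and O. Zeitouni, Subsequential tightness of the maximum of two dimensional Ginzburg--Landau fields, {\em Electron. Commun. Probab.} 24 (2019).

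\end{thebibliography}

\end{document}
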